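\documentclass{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Conjugate distance functions and norm-attaining operators of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Norm-attaining operator ; Bishop-Phelps Theorem ; Legendre-Fenchel transformation ; heat equation}
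\subjclass[2020]{46B04 ; 46B20 ; 47A30 ; 49J53}

\begin{abstract}
  We consider the problem, posed by Kadets, López, Martín and Werner, of whether a Banach space must carry norm-attaining operators of rank greater than one.
  For real scalars the answer is positive in every finite rank: if $E$ and $F$ have dimension at least $n$, then some operator of rank $n$ from $E$ to $F$ attains its norm.
  This comes from a second-order form of the Bishop-Phelps Theorem, valid for every closed bounded convex set.
  We prove it by replacing a point with the conjugate of its distance function and moving functionals along a heat flow.
  For complex scalars the answer is negative: $c_0$ has an equivalent norm for which every norm-attaining operator into a strictly convex space has rank at most one.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In 1961, Bishop and Phelps \cite{BP61} proved that the norm-attaining functionals are dense in the dual of any Banach space, and two years later Lindenstrauss \cite{Lin63} showed that the corresponding statement for operators is false.
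For functionals, mere existence is settled by the Hahn-Banach Theorem.
For operators of rank two, even existence is a problem.
The natural way to obtain one is to factor through the quotient by a proximinal subspace of codimension two, and Read \cite{Rea18} constructed a space which has no such subspace.

In 2019, Kadets, López, Martín and Werner \cite[Problem~2.1]{KLMW20} asked whether there is a norm-attaining operator of rank two between any two real Banach spaces of dimension at least two.
They observed that in every rank the Euclidean range is the decisive one.
They also obtained operators of rank $n$ when the set of norm-attaining functionals on the domain contains an $n$-dimensional subspace, and of rank two when it contains a non-trivial cone.
Both hypotheses can fail, by Rmoutil \cite{Rmo17} and Martín \cite{Mar25} respectively.
Domains with the Radon-Nikodým property are covered by Bourgain \cite{Bou77}, but we know of no published result giving a Hilbert-valued norm-attaining operator of rank above one on an arbitrary domain.

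Our approach has some resemblance to an idea used for quite different ends by Ben Yaacov and Henson \cite{BH17}.
In order to study generic orbits in the Gurarij space, they represent a vector by its distance function, a convex Katětov function in the sense of \cite{Ben14}, and read its properties off the Legendre-Fenchel conjugate.
Conjugation turns distances in the space into bounded perturbations in the dual.
Moreover, the values of the conjugate on the dual sphere govern the norm-preserving extensions of functionals, and can be prescribed with considerable freedom.
These two features have analogues in the present paper, which has three aims:
\begin{itemize}
\item Prove a Bishop-Phelps Theorem of second order, in which the convex set curves away from the supporting hyperplane in any given finite number of directions.
\item Deduce that every infinite-dimensional real Banach space carries norm-attaining operators of every finite rank, into any range of sufficient dimension.
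  This answers the question above, together with its analogue in all higher ranks.
\item Show that over the complex field the answer is the opposite one, already in rank two.
\end{itemize}

\medskip

In Section~\ref{sec:Conjugates} we compute the conjugate of a distance function restricted to a convex set, and define support to order two.
In Section~\ref{sec:Heat} we show that the tangent planes of a solution of the heat equation with a bounded source are, up to a quadratic error, averages of its earlier values.
The estimates used there are classical.

The heart of the paper is Section~\ref{sec:Flows}.
A family of functionals, indexed by a torus, evolves by such an equation, while a majorant for its support function is lowered until the two meet.
We need them to meet at a point of the space, rather than of its bidual.
As in the arguments of Bishop and Phelps \cite{BP63} and of Ekeland \cite{Eke74}, this point is the limit of a sequence whose steps are paid for by the decrease of a positive quantity.
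Here that quantity is the \emph{rate} at which the majorant descends (Lemma~\ref{lem:Step}).

In Section~\ref{sec:Existence} we obtain the second-order theorem (Theorem~\ref{thm:SecondOrder}) and the existence of norm-attaining operators (Corollary~\ref{cor:EveryRank}).
In fact, every operator into $\ell_2^n$ becomes a limit of norm-attaining ones after a distortion of the range which is bounded in terms of $n$ alone (Theorem~\ref{thm:Euclidean}).
Section~\ref{sec:Complex} contains the complex counter-example (Theorem~\ref{thm:Complex}), as well as a convex body in $c_0$ for which the complex Bishop-Phelps Theorem fails.

\medskip

Scalars are real except in Section~\ref{sec:Complex}, and no space is assumed to be separable.
The closed unit ball of $E$ is $B(E)$, the value of $\lambda \in E^*$ at $x$ is $\lambda x$, and $|\cdot|$ is the Euclidean norm.
We fix an integer $d \geq 1$.
In Sections~\ref{sec:Heat} to~\ref{sec:Existence}, the letter $A$ stands for positive constants which depend only on $d$.

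\section{Distance functions and their conjugates}
\label{sec:Conjugates}

The following form of the Hahn-Banach Theorem will be needed twice.

\begin{fct}[Mazur and Orlicz \cite{MO53}]
  \label{fct:MazurOrlicz}
  Let $N$ be a sublinear function on a real vector space and $S$ a non-empty convex subset.
  Then there is a linear functional $\ell \leq N$ such that $\inf_S \ell = \inf_S N$.
\end{fct}

\begin{conv}
  Until the end of Section~\ref{sec:Flows}, $E$ is a Banach space and $C \subseteq \frac12 B(E)$ is non-empty, closed and convex.
  For $\lambda \in E^*$ and $x \in C$ we write
  \begin{gather*}
    \sigma(\lambda) = \sup_{z \in C} \lambda z,
    \qquad
    \sigma_x(\lambda) = \sigma(\lambda) - \lambda x.
  \end{gather*}
  Both functions are sublinear and $1$-Lipschitz, and $\sigma_x \geq 0$.
\end{conv}

\begin{dfn}
  For $x \in C$ and $b > 0$, let $f_{x,b}(z) = b\|z-x\|$ on $C$, extended by $\infty$ outside $C$.
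  Its \emph{conjugate} is
  \begin{gather*}
    f_{x,b}^*(\lambda) = \sup_{z \in C} \bigl( \lambda z - b\|z-x\| \bigr), \qquad \lambda \in E^*.
  \end{gather*}
\end{dfn}

Up to the factor $b$, this is the convex Katětov function of $x$ on $C$, with its conjugate as in \cite[Section~4]{BH17}.
When $f_{x,b}^*(\lambda) - \lambda x$ is large, there is a point of $C$ which improves on $x$ by more than it costs to move there.
When it is small, we can improve $\lambda$ instead.

\begin{lem}
  \label{lem:Conjugate}
  Let $x \in C$ and $b > 0$.
  \begin{enumerate}
  \item For every $\lambda \in E^*$ we have $f_{x,b}^*(\lambda) - \lambda x = \min_{\|h\| \leq b} \sigma_x(\lambda + h)$.
  \item Let $K$ be a compact metric space, and let $\varphi\colon K \to E^*$ and $v\colon K \to \bR$ be continuous, with $f_{x,b}^*\bigl(\varphi(\theta)\bigr) - \varphi(\theta)x < v(\theta)$ for all $\theta$.
    Then there is a continuous $h\colon K \to b B(E^*)$ such that $\sigma_x \circ (\varphi + h) < v$.
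  \end{enumerate}
\end{lem}
\begin{proof}
  The inequality $\leq$ in the first item is clear.
  For the other one, apply Fact~\ref{fct:MazurOrlicz} to $N(y) = b\|y\| - \lambda y$ and $S = C - x$, and let $h = -\ell - \lambda$.
  Then $\|h\| \leq b$, and $\sigma_x(\lambda + h) = -\inf_S \ell = -\inf_S N = f_{x,b}^*(\lambda) - \lambda x$.

  For the second item, the first one provides at each $\theta$ a constant $h$ which works at $\theta$, and therefore near $\theta$.
  Since $\sigma_x$ is convex, these can be combined by a partition of unity.
\end{proof}

The next notion is modelled on the \emph{mates} of \cite[Section~4]{KLMW20}.
For $\bar\mu \in (E^*)^d$ we write $\bar\mu z = (\mu_1 z,\ldots,\mu_d z) \in \bR^d$, and $\xi \cdot \bar\mu = \sum \xi_i \mu_i$ for $\xi \in \bR^d$.

\begin{dfn}
  We say that $(\lambda,\bar\mu)$ \emph{supports $C$ at $x \in C$ to order two}, with constant $\kappa > 0$, if
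  \begin{gather*}
    \lambda z + \kappa |\bar\mu(z-x)|^2 \leq \lambda x \qquad \text{for all } z \in C.
  \end{gather*}
\end{dfn}

\begin{lem}
  \label{lem:OrderTwo}
  Let $x \in C$ satisfy $\lambda x = \sigma(\lambda)$.
  Assume that for some $q \in \bR^d$ and $M > 0$ we have $\sigma(\lambda + \xi \cdot \bar\mu) \leq \sigma(\lambda) + \xi \cdot q + M|\xi|^2$ for all $\xi \in \bR^d$.
  Then $(\lambda,\bar\mu)$ supports $C$ at $x$ to order two, with constant $1/(4M)$.
\end{lem}
\begin{proof}
  Evaluating at $x$ gives $\xi \cdot (\bar\mu x - q) \leq M|\xi|^2$ for all $\xi$, so $q = \bar\mu x$.
  Evaluating at $z \in C$ then gives $\lambda(z-x) + \xi \cdot \bar\mu(z-x) \leq M|\xi|^2$, and we take $\xi = \bar\mu(z-x)/(2M)$.
\end{proof}

\section{The heat equation with a bounded source}
\label{sec:Heat}

Let $\bT = (\bR/2\pi\bZ)^d$.
For a Banach space $V$, let $\cC(V)$ be the space of continuous maps $\bT \to V$ with the supremum norm.
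Let $g_t$ be the centred Gaussian density on $\bR^d$ with covariance $tI$, and for $U \in \cC(V)$ let
\begin{gather*}
  P_t U(\theta) = \int U(\theta + \zeta) g_t(\zeta) \, d\zeta.
\end{gather*}
This is a strongly continuous semigroup of contractions.
By Jensen's inequality, $N \circ P_t U \leq P_t(N \circ U)$ for every continuous convex $N\colon V \to \bR$.
Differentiating the kernel, we have
\begin{gather}
  \label{eq:Kernel}
  \partial_i P_t U(\theta) = \int U(\theta + \zeta) \frac{\zeta_i}{t} g_t(\zeta) \, d\zeta,
  \qquad
  \|\partial_i P_t U\| \leq t^{-1/2} \|U\|,
  \qquad
  \|\partial_i \partial_j \partial_l P_t U\| \leq A t^{-3/2} \|U\|.
\end{gather}
If $U$ is of class $C^2$, then $P_t U - U = \frac12 \int_0^t P_r \Delta U \, dr$.

\begin{dfn}
  Let $I$ be an interval and $c > 0$.
  A bounded family $(U_t)_{t \in I}$ in $\cC(V)$ is a \emph{$c$-solution} if there is a strongly measurable $k\colon I \to \cC(V)$, its \emph{source}, such that $\|k_r\| \leq c$ for all $r$ and
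  \begin{gather*}
    U_t = P_{t-t'} U_{t'} + \int_{t'}^t P_{t-r} k_r \, dr \qquad \text{for all } t' \leq t \text{ in } I.
  \end{gather*}
\end{dfn}

A $c$-solution is continuous in $t$.
Two $c$-solutions on adjacent intervals which agree at the common end-point form a single one, and the formula extends a $c$-solution to a finite right end-point of $I$.
A $C^2$ function $U$ with $\|\Delta U\| \leq 2c$ is a $c$-solution which is constant in time.
Finally, if $[t-\rho,t] \subseteq I$ with $\rho > 0$, then \eqref{eq:Kernel} shows that $U_t$ is of class $C^1$ and
\begin{gather}
  \label{eq:Duhamel}
  \|U_t - P_\rho U_{t-\rho}\| \leq c\rho,
  \qquad
  \|\partial_i U_t - \partial_i P_\rho U_{t-\rho}\| \leq 2c\sqrt\rho.
\end{gather}

The second derivatives of $U_t$ need not be bounded, so we cannot use Taylor's formula to compare $U_t$ with its tangent planes.
For estimating convex functions, the following is just as good, because the measure in it is positive.

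\begin{lem}
  \label{lem:Tangent}
  For every non-zero $\xi \in \bR^d$ there are $\rho > 0$ and a probability measure $\nu$ on $\bR^d$ with the following property.
  For every $c$-solution $U$ on $(-\infty,t]$, with values in any Banach space, and every $\theta \in \bT$,
  \begin{gather*}
    \left\| \int U_{t-\rho}(\theta + \zeta) \, d\nu(\zeta) - U_t(\theta) - \xi \cdot \nabla U_t(\theta) \right\| \leq A c |\xi|^2.
  \end{gather*}
\end{lem}
\begin{proof}
  Let $\sqrt\rho = 2 \sum |\xi_i|$, and let $\nu$ have the density
  \begin{gather*}
    \Bigl( 1 + \sum_i \frac{\xi_i \sqrt e}{\sqrt\rho} \sin \frac{\zeta_i}{\sqrt\rho} \Bigr) g_\rho(\zeta).
  \end{gather*}
  It is positive since $\sqrt e < 2$, and has integral one since the sine is odd.
  Define
  \begin{gather*}
    q_i(\zeta) = \frac{\zeta_i}{\sqrt\rho} - \sqrt e \sin \frac{\zeta_i}{\sqrt\rho},
    \qquad
    Q_i Y(\theta) = \int Y(\theta + \zeta) q_i(\zeta) g_\rho(\zeta) \, d\zeta.
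  \end{gather*}
  By \eqref{eq:Kernel}, the integral in the statement is the value at $\theta$ of
  \begin{gather*}
    P_\rho U_{t-\rho} + \sum_i \xi_i \, \partial_i P_\rho U_{t-\rho} - \rho^{-1/2} \sum_i \xi_i \, Q_i U_{t-\rho}.
  \end{gather*}
  In view of \eqref{eq:Duhamel}, it will be enough to show that $\|Q_i U_{t-\rho}\| \leq Ac\rho$.

  The function $q_i$ is odd and depends only on $\zeta_i$, and a standard Gaussian variable $Z$ satisfies $\mathbf{E}[Z \sin Z] = e^{-1/2}$.
  Therefore $q_i g_\rho$ annihilates all polynomials of degree at most two.
  Taylor's formula bounds $\|Q_i Y\|$ by $A \rho^{3/2}$ times the supremum of the third derivatives of $Y$.
  Together with \eqref{eq:Kernel} and the trivial bound $\|Q_i Y\| \leq 3\|Y\|$, this yields
  \begin{gather*}
    \|Q_i P_r Y\| \leq A \min\bigl( 1, (\rho/r)^{3/2} \bigr) \|Y\|.
  \end{gather*}
  For every $R > 0$ we have $U_{t-\rho} = P_R U_{t-\rho-R} + \int_0^R P_r k_{t-\rho-r} \, dr$.
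  Apply $Q_i$ and let $R \to \infty$.
  Since $U$ is bounded, the first term disappears, and the second is bounded by $Ac \int_0^\infty \min\bigl(1,(\rho/r)^{3/2}\bigr) \, dr = 3Ac\rho$.
\end{proof}

\section{Flows and contact points}
\label{sec:Flows}

We fix $c > 0$.
For $\gamma \in \cC(E^*)$ and $x \in E$, we denote by $\gamma x$ the real function $\theta \mapsto \gamma(\theta)x$.

\begin{dfn}
  A \emph{flow} on an interval $I$ is a pair $(\gamma,w)$, where $\gamma$ is an $E^*$-valued $c$-solution on $I$, $w$ is a real $2c$-solution on $I$, and $\sigma \circ \gamma_t \leq w_t$ for all $t \in I$.
  Thus $w_t - \gamma_t x \geq 0$ for every $x \in C$.
  A triple $(t,\theta,x) \in I \times \bT \times C$ is a \emph{contact point} if $w_t(\theta) = \gamma_t(\theta)x$.
\end{dfn}

\begin{prp}
  \label{prp:Contact}
  Let $(t,\theta,x)$ be a contact point of a flow $(\gamma,w)$ on $(-\infty,t]$.
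  Then $\bigl( \gamma_t(\theta), \nabla \gamma_t(\theta) \bigr)$ supports $C$ at $x$ to order two, with constant $1/(Ac)$.
\end{prp}
\begin{proof}
  Let $\lambda = \gamma_t(\theta)$ and $\bar\mu = \nabla\gamma_t(\theta)$, so $\lambda x = \sigma(\lambda) = w_t(\theta)$.
  Given $\xi \neq 0$, we apply Lemma~\ref{lem:Tangent} to $\gamma$, then Jensen's inequality, and then Lemma~\ref{lem:Tangent} to $w$:
  \begin{gather*}
    \sigma(\lambda + \xi \cdot \bar\mu)
    \leq \int w_{t-\rho}(\theta + \zeta) \, d\nu(\zeta) + Ac|\xi|^2
    \leq \sigma(\lambda) + \xi \cdot \nabla w_t(\theta) + 3Ac|\xi|^2.
  \end{gather*}
  Lemma~\ref{lem:OrderTwo} applies.
\end{proof}

It remains to produce a contact point.
Suppose that, after smoothing for a time $s$, the gap $w_0 - \gamma_0 x$ is somewhere less than $ps$.
We think of $p$ as the rate at which $w$ must be lowered in order to reach $x$.
The following lemma replaces $s$ with an arbitrarily short time, and any displacement of $x$ is compensated by a proportional decrease of the rate.

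\begin{lem}
  \label{lem:Step}
  Let $\gamma_0 \in \cC(E^*)$ and $w_0 \in \cC(\bR)$ satisfy $\sigma \circ \gamma_0 \leq w_0$.
  Let $x \in C$, $s > 0$ and $p \leq c$ be such that
  \begin{gather*}
    \min_\bT P_s(w_0 - \gamma_0 x) < ps.
  \end{gather*}
  Then there is $\tau \in (0,s)$ such that, for every small enough $u > 0$, there are a flow $(\gamma,w)$ on $[0,\tau-u]$ starting at $(\gamma_0,w_0)$ and a point $x' \in C$ satisfying
  \begin{gather*}
    \min_\bT P_u(w_{\tau-u} - \gamma_{\tau-u} x') < \bigl( p - c\|x'-x\| \bigr) u.
  \end{gather*}
\end{lem}
\begin{proof}
  We first choose $\tau$.
  Let $W_t = P_t(w_0 - \gamma_0 x)$.
  By a \emph{control} we mean an $E^*$-valued source $k$ bounded by $c$.
  Let $\gamma^k$ be the corresponding $c$-solution starting at $\gamma_0$, and let $e^k_t = \sigma_x \circ \gamma^k_t - W_t$.
  Since $\sigma_x$ is convex and $1$-Lipschitz,
  \begin{gather}
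    \label{eq:Growth}
    \max_\bT e^k_t \leq \max_\bT e^k_{t'} + \int_{t'}^t \|k_r\| \, dr, \qquad t' \leq t.
  \end{gather}
  As $e^k_0 \leq 0$, we have in particular $e^k_t \leq ct$.
  For $\tau \in [0,s]$ define
  \begin{gather*}
    J(k,\tau) = \max_{\theta \in \bT, \ 0 \leq t \leq \tau} \bigl( e^k_t(\theta) - c(\tau-t) \bigr),
    \qquad
    m(\tau) = \inf_k J(k,\tau).
  \end{gather*}
  Extending a control by zero, we see from \eqref{eq:Growth} that $m$ is non-increasing.
  We have $m(0) \leq 0$, and $\sigma_x \geq 0$ implies that $m(s) \geq -\min W_s > -ps$.

  The function $m_+(\tau) = \max\bigl(m(\tau),-c\tau\bigr)$ is non-increasing, and decreases by less than $ps$ on $[0,s]$.
  By Lebesgue's theorem on monotone functions, it has a point of differentiability $\tau \in (0,s)$ at which $-m_+'(\tau) < p$.
  We fix this $\tau$.
  If we had $m_+(\tau) = -c\tau$, then the non-negative function $m_+(t) + ct$ would have a minimum at $\tau$, whence $-m_+'(\tau) = c \geq p$.
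  Therefore $m(t) = m_+(t) > -ct$ for all $t$ near $\tau$.
  Choose $p_1$ and $p_2$ with $-m'(\tau) < p_1 < p_2 < p$.
  For each small $u > 0$ we may now choose a control $k^u$ on $[0,\tau-u]$ such that $m_u = J(k^u,\tau-u)$ satisfies
  \begin{gather}
    \label{eq:NearOptimal}
    -c(\tau-u) < m_u < m(\tau) + p_1 u.
  \end{gather}

  Next we dualise the problem which defines $m(\tau)$.
  It is essential that this be done once, independently of $u$.
  Let $K = \bT \times [0,\tau]$ and $v(\theta,t) = -W_t(\theta) - c(\tau-t)$.
  On $C(K,E^*) \times C(K,\bR)$ consider the sublinear function $N(\gamma,y) = \max_K (\sigma_x \circ \gamma + y)$, and the convex set of all pairs $(\gamma^k,v)$.
  The infimum of $N$ on this set is $m(\tau)$.
  Fact~\ref{fct:MazurOrlicz} provides a linear functional $\ell \leq N$ with the same infimum.
  Since $\ell(0,y) \leq \max y$, we can write $\ell(\gamma,y) = \Phi(\gamma) + \int y \, d\pi$, where $\pi$ is a probability measure on $K$.
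  Taking $y = -\sigma_x \circ \gamma$, we obtain the first of the following inequalities, and the second holds for every control $k$:
  \begin{gather}
    \label{eq:Dual}
    \Phi(\gamma) \leq \int \sigma_x \circ \gamma \, d\pi,
    \qquad
    m(\tau) \leq \Phi(\gamma^k) + \int v \, d\pi.
  \end{gather}
  In particular $|\Phi(\gamma)| \leq \int \|\gamma\| \, d\pi$.
  Thus $\Phi$ extends continuously to the Bochner space $L^1(\pi,E^*)$, where the first inequality continues to hold.
  For $h \in \cC(E^*)$, let $\Phi_0(h)$ be the value of $\Phi$ at the function which equals $h$ on $\{t = \tau\}$ and vanishes elsewhere.
  Choose $\eta > 0$ with $c\eta < p_2 - p_1$, and $h_0 \in \cC(E^*)$ such that $\|h_0\| \leq 1$ and $\Phi_0(h_0) < -\|\Phi_0\| + \eta$.

  Extend $k^u$ to $[0,\tau]$ by the constant value $ch_0$.
  Let $\gamma$ be the corresponding solution, and let $\varphi = P_u \gamma_{\tau-u}$.
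  We claim that if $u$ is small enough, then there is $\theta' \in \bT$ such that
  \begin{gather}
    \label{eq:Claim}
    f^*_{x,cu}\bigl(\varphi(\theta')\bigr) - \varphi(\theta')x \geq W_\tau(\theta') + m_u - p_2 u.
  \end{gather}
  Indeed, assume that there is none.
  By Lemma~\ref{lem:Conjugate} there is $h \in \cC(E^*)$ with $\|h\| \leq cu$ and
  \begin{gather*}
    \sigma_x \circ (\varphi + h) < W_\tau + m_u - p_2 u.
  \end{gather*}
  Let $\tilde\gamma$ agree with $\gamma$ for $t < \tau$, and with $\varphi + h$ for $t = \tau$.
  We have
  \begin{gather*}
    \gamma_\tau = \varphi + c \int_0^u P_r h_0 \, dr = \varphi + cu h_0 + o(u),
  \end{gather*}
  where the error depends only on $u$ and $h_0$.
  Since $-\Phi_0(h) \leq cu\|\Phi_0\|$, it follows that
  \begin{gather*}
    \Phi(\gamma) - \Phi(\tilde\gamma) = cu \, \Phi_0(h_0) - \Phi_0(h) + o(u) \leq c\eta u + o(u).
  \end{gather*}
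  On the other hand, by the definition of $m_u$, by \eqref{eq:Growth} and by the choice of $h$, respectively,
  \begin{gather*}
    \sigma_x \circ \tilde\gamma + v \leq
    \begin{cases}
      m_u - cu & t \leq \tau - u, \\
      m_u + cu & \tau - u < t < \tau, \\
      m_u - p_2 u & t = \tau.
    \end{cases}
  \end{gather*}
  The $\pi$-measure of the middle region tends to zero with $u$, and $p_2 \leq c$.
  Therefore \eqref{eq:Dual} and \eqref{eq:NearOptimal} give
  \begin{gather*}
    m(\tau) \leq m_u - p_2 u + c\eta u + o(u) \leq m(\tau) - (p_2 - p_1 - c\eta) u + o(u).
  \end{gather*}
  This is impossible for small $u$, which proves the claim.

  Lastly, we construct $w$.
  For $0 \leq t \leq \tau - u$ let
  \begin{gather*}
    a(t) = \min\bigl( ct, \ m_u + c(\tau-u-t) \bigr),
    \qquad
    w_t = W_t + \gamma_t x + a(t).
  \end{gather*}
  We have $a(0) = 0$ by \eqref{eq:NearOptimal}, and $a(\tau-u) = m_u$ since $m_u \leq c(\tau-u)$ by \eqref{eq:Growth}.
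  Thus $w$ starts at $w_0$, and is a $2c$-solution with source $k^u_t x + a'(t)$.
  By \eqref{eq:Growth} and the definition of $m_u$ we have $\sigma_x \circ \gamma_t - W_t \leq a(t)$, that is to say $\sigma \circ \gamma_t \leq w_t$.
  So $(\gamma,w)$ is a flow on $[0,\tau-u]$.
  By \eqref{eq:Claim}, and since $p_2 < p$, there is $x' \in C$ such that
  \begin{gather*}
    \varphi(\theta')(x'-x) - cu\|x'-x\| > W_\tau(\theta') + m_u - pu.
  \end{gather*}
  As $P_u(w_{\tau-u} - \gamma_{\tau-u}x') = W_\tau + m_u - \varphi(x'-x)$, this is the desired inequality.
\end{proof}

\begin{thm}
  \label{thm:Contact}
  Let $\gamma_0\colon \bT \to E^*$ and $w_0\colon \bT \to \bR$ be of class $C^2$, with $\|\Delta\gamma_0\| \leq c/2$ and $\|\Delta w_0\| \leq c/2$.
  Assume that $\sigma \circ \gamma_0 \leq w_0$, and that the set $Z \subseteq \bT$ on which equality holds is not empty.
  Then for every $\varepsilon > 0$ there are $\theta \in Z$, $x \in C$ and $(\lambda,\bar\mu)$ such that
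  \begin{gather*}
    \|\lambda - \gamma_0(\theta)\| < \varepsilon,
    \qquad
    \|\mu_i - \partial_i \gamma_0(\theta)\| < \varepsilon \quad (1 \leq i \leq d),
  \end{gather*}
  and $(\lambda,\bar\mu)$ supports $C$ at $x$ to order two, with constant $1/(Ac)$.
\end{thm}
\begin{proof}
  Letting $(\gamma_t,w_t) = (\gamma_0,w_0)$ for $t \leq 0$, we obtain a flow on $(-\infty,0]$.
  Fix a small $s_0 > 0$ and a point $\theta_0 \in Z$, and choose $x_0 \in C$ with $w_0(\theta_0) - \gamma_0(\theta_0)x_0 < cs_0/2$.
  The Laplacian of $w_0 - \gamma_0 x_0$ is bounded by $c$, so $P_{s_0}(w_0 - \gamma_0 x_0)(\theta_0) < cs_0$.
  Let $t_0 = 0$ and $p_0 = c$.

  Applying Lemma~\ref{lem:Step} repeatedly, we extend the flow to $(-\infty,t_n]$, where $(t_n)$ is increasing, and obtain $x_n \in C$, $\theta_n \in \bT$, $s_n > 0$ and $p_n \leq c$ such that
  \begin{gather*}
    0 \leq P_{s_n}(w_{t_n} - \gamma_{t_n} x_n)(\theta_n) < p_n s_n,
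    \\
    p_{n+1} = p_n - c\|x_{n+1} - x_n\|,
    \qquad
    s_{n+1} \leq s_n/2,
    \qquad
    t_{n+1} + s_{n+1} \leq t_n + s_n.
  \end{gather*}
  In particular every $p_n$ is positive, so $\sum \|x_{n+1} - x_n\| \leq 1$ and $x_n \to x \in C$.
  Also $t_n \to t \leq s_0$, and the flow extends to $(-\infty,t]$ by continuity.
  The functions $P_{s_n}(w_{t_n} - \gamma_{t_n}x_n)$ converge uniformly to $w_t - \gamma_t x$.
  Hence, for any accumulation point $\theta'$ of $(\theta_n)$, the triple $(t,\theta',x)$ is a contact point.
  By Proposition~\ref{prp:Contact}, $\lambda = \gamma_t(\theta')$ and $\bar\mu = \nabla\gamma_t(\theta')$ support $C$ at $x$ as required.

  Now let $s_0 \to 0$.
  By \eqref{eq:Duhamel} with $\rho = t$, we have $\gamma_t \to \gamma_0$ in the $C^1$ norm and $w_t \to w_0$ uniformly, regardless of the choices made.
  Since $\sigma\bigl(\gamma_t(\theta')\bigr) = w_t(\theta')$, the value of $w_0 - \sigma \circ \gamma_0$ at $\theta'$ tends to zero, and by compactness so does the distance from $\theta'$ to $Z$.
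  For $s_0$ small enough, a nearest point $\theta \in Z$ is as desired.
\end{proof}

\section{Existence of norm-attaining operators}
\label{sec:Existence}

We apply Theorem~\ref{thm:Contact} with majorants built from the function $\omega(\theta) = \sum_i (1 - \cos\theta_i)$, which vanishes only at $0 \in \bT$.
The first application reduces to the theorem of Bishop and Phelps \cite{BP63} if one drops the functionals $\mu_i$.

\begin{thm}[Bishop-Phelps Theorem of order two]
  \label{thm:SecondOrder}
  Let $C$ be a non-empty closed bounded convex subset of a real Banach space $E$.
  Then the set of tuples $(\lambda,\mu_1,\ldots,\mu_d)$ for which there exist $x \in C$ and $\kappa > 0$ with
  \begin{gather*}
    \lambda z + \kappa \sum_{i=1}^d (\mu_i z - \mu_i x)^2 \leq \lambda x \qquad \text{for all } z \in C
  \end{gather*}
  is norm dense in $(E^*)^{d+1}$.
\end{thm}
\begin{proof}
  Dilating $C$ only affects $\kappa$, so we may assume that $C \subseteq \frac12 B(E)$.
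  Given $(\lambda^0,\bar\mu^0)$ and $M > 0$, let
  \begin{gather*}
    \gamma_0(\theta) = \lambda^0 + \sum_i (\sin\theta_i) \mu^0_i,
    \qquad
    w_0 = M\omega + \max_\bT (\sigma \circ \gamma_0 - M\omega).
  \end{gather*}
  Theorem~\ref{thm:Contact} applies for $c$ large enough.
  The maximum is at least $\sigma(\lambda^0)$, so every $\theta \in Z$ satisfies $M\omega(\theta) \leq \sigma\bigl(\gamma_0(\theta)\bigr) - \sigma(\lambda^0) \leq \sum \|\mu_i^0\|$.
  For large $M$, therefore, $\theta$ is close to $0$, and $\bigl(\gamma_0(\theta),\nabla\gamma_0(\theta)\bigr)$ is close to $(\lambda^0,\bar\mu^0)$.
\end{proof}

For the unit ball and an operator into a Euclidean space, the constant can be made uniform.

\begin{thm}
  \label{thm:Euclidean}
  For every $n \geq 2$ there is $\beta_n \in (0,1)$ with the following property.
  Let $E$ be a real Banach space, $T\colon E \to \ell_2^n$ an operator of norm one, and $e_0 \in \ell_2^n$ a unit vector such that $\|T^*e_0\| = 1$.
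  Let $D$ be the operator on $\ell_2^n$ which fixes $e_0$ and multiplies its orthogonal complement by $\beta_n$.
  Then $DT$ is a norm limit of norm-attaining operators.
\end{thm}
\begin{proof}
  Let $d = n-1$, and complete $e_0$ to an orthonormal basis $e_0,\ldots,e_d$.
  Take
  \begin{gather*}
    C = \tfrac12 B(E),
    \qquad
    \gamma_0(\theta) = T^*\Bigl( e_0 + \sum_{i=1}^d (\sin\theta_i) e_i \Bigr),
    \qquad
    w_0 = \tfrac12 + \omega.
  \end{gather*}
  Then $\sigma \circ \gamma_0 \leq \frac12 \bigl(1 + \sum \sin^2\theta_i\bigr)^{1/2} \leq \frac12 + \frac12\omega$, so Theorem~\ref{thm:Contact} applies with $c = 2d$ and $Z = \{0\}$.
  After rescaling we obtain $\kappa \in (0,1]$, depending only on $n$, and for each $\varepsilon > 0$ a point $x \in B(E)$ and functionals $\lambda$, $\mu_i$, within $\varepsilon$ of $T^*e_0$, $T^*e_i$, such that
  \begin{gather*}
    \lambda z + \kappa|\bar\mu(z-x)|^2 \leq \lambda x \qquad \text{for all } z \in B(E).
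  \end{gather*}
  In particular, $a = \lambda x$ is the norm of $\lambda$.
  As $\varepsilon \to 0$ we have $a \to 1$, so $\langle Tx,e_0 \rangle \to 1$, and since $|Tx| \leq 1$, also $\bar\mu x \to 0$.

  Let $\beta_n = \sqrt\kappa/2$, and define $S\colon E \to \ell_2^n$, in the chosen basis, by
  \begin{gather*}
    Sz = \Bigl( \lambda z, \ \beta_n \bigl( \bar\mu z - \tfrac{\lambda z}{a} \, \bar\mu x \bigr) \Bigr).
  \end{gather*}
  Then $S \to DT$ as $\varepsilon \to 0$, and $|Sx| = a$.
  It remains to check that $|Sz| \leq a$ for $z \in B(E)$ when $\varepsilon$ is small.
  By symmetry we may assume that $\lambda z \geq 0$, so $r = a - \lambda z$ lies in $[0,a]$, and
  \begin{gather*}
    \bigl| \bar\mu z - \tfrac{\lambda z}{a} \, \bar\mu x \bigr|^2
    = \bigl| \bar\mu(z-x) + \tfrac{r}{a} \, \bar\mu x \bigr|^2
    \leq r \Bigl( \frac{2}{\kappa} + \frac{2|\bar\mu x|^2}{a} \Bigr).
  \end{gather*}
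  The last factor, multiplied by $\beta_n^2$, tends to $\frac12$, and is therefore eventually less than $a$.
  Then $|Sz|^2 \leq (a-r)^2 + ar \leq a^2$.
\end{proof}

We can now answer \cite[Problem~2.1]{KLMW20}, in all ranks.
The passage from the Euclidean range to a general one is taken from \cite[Remark~2.2]{KLMW20}.

\begin{cor}
  \label{cor:EveryRank}
  Let $n \geq 1$, and let $E$ and $F$ be real Banach spaces of dimension at least $n$.
  Then there is a norm-attaining operator from $E$ to $F$ whose rank is exactly $n$.
\end{cor}
\begin{proof}
  We may assume that $n \geq 2$.
  Apply Theorem~\ref{thm:Euclidean} to a surjection $T\colon E \to \ell_2^n$ of norm one.
  Since $DT$ is surjective, so is every operator close to it.
  Hence there is a surjection $S\colon E \to \ell_2^n$ which attains its norm, say at $x$.
  Let $R\colon \ell_2^n \to F$ be injective.
  Composing it with an orthogonal map, we may assume that $R$ attains its norm at $Sx/|Sx|$.
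  Then $RS$ has rank $n$, and $\|RSx\| = \|R\| \|S\|$.
\end{proof}

One cannot go on to infinite rank, since every norm-attaining operator from $c_0$ into a strictly convex space has finite rank \cite{Lin63}.
Our proof makes $\beta_n$ decrease with $n$, which leaves the following.

\begin{qst}
  Can $\beta_n$ in Theorem~\ref{thm:Euclidean} be chosen independently of $n$?
\end{qst}

\section{Non-existence over the complex field}
\label{sec:Complex}

From now on, spaces and operators are complex, and we identify $c_0^*$ with $\ell_1$ by $\lambda x = \sum_{n \geq 1} \lambda_n x_n$.

In \cite{BH17}, the conjugate of a type determines on the dual sphere how functionals extend to a new vector, and when the antipode identity holds the norm-preserving extension is unique.
The resulting value need not depend linearly on the functional.
Our construction is similar in that it prescribes values at all the coordinate vectors of $c_0$ at once, by functions which are not holomorphic in any direction other than the radial one.
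Renorming $c_0$ by means of a series in order to restrict norm attainment goes back to Read \cite{Rea18}.

For $j,l \geq 1$ and $\psi \in \ell_2$, let
\begin{gather*}
  u_{jl}(\psi) = \psi_j^2 \, \overline{\psi_l} \, |\psi|^{-2}, \qquad u_{jl}(0) = 0.
\end{gather*}
Then $|u_{jl}(\psi)| \leq |\psi|$ and $u_{jl}(\zeta\psi) = \zeta u_{jl}(\psi)$ for $\zeta \in \bC$.

\begin{lem}
  \label{lem:Cubic}
  There is $M \geq 1$ such that, for all $j$ and $l$, the function $u_{jl}$ is $M$-Lipschitz, and $|\psi| + \re\bigl(a u_{jl}(\psi)\bigr)$ is a convex function of $\psi$ whenever $|a| \leq 1/M$.
\end{lem}
\begin{proof}
  Away from $0$, the functions $u_{jl}$ are smooth in the real sense, and their first two derivatives on the unit sphere have a common bound $M \geq 1$.
  By homogeneity, the Hessians of $u_{jl}$ and of $|\cdot|$ at a unit vector $\psi$ annihilate $\psi$.
  On the real orthogonal complement of $\psi$, the Hessian of $|\cdot|$ is the identity.
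  This gives convexity along lines which avoid $0$, and along the others by continuity.
\end{proof}

Enumerate the $u_{jl}$ as $(u_n)_{n \geq 1}$, repeating each infinitely often.
Let $\varepsilon_n = 2^{-n}/M$, define $J\colon \ell_1 \to \ell_2$ by $(J\lambda)_n = 2^{-n}\lambda_n$, and put
\begin{gather*}
  N(\lambda) = |J\lambda| + \sum_n \bigl| \lambda_n - \varepsilon_n u_n(J\lambda) \bigr|, \qquad \lambda \in \ell_1.
\end{gather*}

\begin{lem}
  \label{lem:DualNorm}
  The function $N$ is the dual norm of an equivalent norm on $c_0$.
\end{lem}
\begin{proof}
  We have $N(\zeta\lambda) = |\zeta| N(\lambda)$ and $\|\lambda\|_1 \leq N(\lambda) \leq 2\|\lambda\|_1$.
  Moreover, $N$ is the supremum of the functions
  \begin{gather*}
    \Bigl( |J\lambda| - \sum_n \varepsilon_n \re\bigl( \alpha_n u_n(J\lambda) \bigr) \Bigr) + \re \sum_n \alpha_n \lambda_n,
  \end{gather*}
  over all finitely supported $\alpha$ with $|\alpha_n| \leq 1$.
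  By Lemma~\ref{lem:Cubic}, the expression in brackets is a continuous convex function of $J\lambda$, and $J$ is weak$^*$-to-weak continuous.
  Therefore $N$ is convex and weak$^*$ lower semi-continuous.
\end{proof}

\begin{thm}
  \label{thm:Complex}
  Let $E$ be complex $c_0$, equipped with the norm whose dual is $N$.
  Then every norm-attaining operator from $E$ into a strictly convex complex Banach space has rank at most one.
\end{thm}
\begin{proof}
  Let $S\colon E \to F$ be such an operator, with $\|S\| = \|Sx\| = \|x\| = 1$.
  Choose a functional of norm one which takes the value one at $Sx$, and let $\lambda$ be its image under $S^*$, so $\lambda x = N(\lambda) = 1$.

  We begin by describing the subdifferential $\partial N(\lambda) = \{z \in B(E^{**}) : \lambda z = 1\}$.
  Let $\psi = J\lambda$ and $b_n = \lambda_n - \varepsilon_n u_n(\psi)$, and consider the real-linear maps
  \begin{gather*}
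    L_n \mu = \mu_n - \varepsilon_n Du_n(\psi)[J\mu], \qquad \mu \in \ell_1.
  \end{gather*}
  Note that $\sum |L_n\mu| < \infty$.
  Let $\Gamma$ consist of all $\alpha \in \ell_\infty$ such that $|\alpha_n| \leq 1$ and $\alpha_n b_n = |b_n|$ for all $n$.
  For $\alpha \in \Gamma$ define $z_\alpha \in \ell_\infty$ by
  \begin{gather*}
    \re \mu z_\alpha = \re \langle J\mu, \psi/|\psi| \rangle + \sum_n \re(\alpha_n L_n\mu), \qquad \mu \in \ell_1.
  \end{gather*}
  Differentiating $N$ term by term, as dominated convergence allows, we find that its one-sided derivative at $\lambda$ in the direction $\mu$ is $\max_{\alpha \in \Gamma} \re \mu z_\alpha$.
  The set $\{z_\alpha : \alpha \in \Gamma\}$ is convex and weak$^*$ compact, so it equals $\partial N(\lambda)$.
  In addition, $\re \mu(z_\alpha - \alpha)$ is a bounded real-linear function of $J\mu$, whence $z_\alpha - \alpha \in c_0$.

  In particular $x = z_\alpha$ for some $\alpha \in \Gamma \cap c_0$.
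  For all large $n$ we have $|\alpha_n| < \frac12$, which forces $b_n = 0$.
  For such $n$, and for $|\zeta| \leq \frac12$, adding $\pm\zeta$ to the $n$th coordinate of $\alpha$ leaves it in $\Gamma \cap c_0$.
  We obtain points $x \pm y \in B(E)$, where
  \begin{gather*}
    \re \mu y = \re(\zeta L_n \mu), \qquad \mu \in \ell_1.
  \end{gather*}
  Since $\|Sx \pm Sy\| \leq 1 = \|Sx\|$ and $F$ is strictly convex, $Sy = 0$.
  As $\zeta$ was arbitrary, $L_n$ vanishes on the range of $S^*$.

  Let $\mu$ belong to this range, and let $v = J\mu$.
  The range contains $i\mu$ as well, so the anti-linear part $\frac12\bigl(L_n\mu + iL_n(i\mu)\bigr)$ is zero for all large $n$.
  Every $u_{jl}$ occurs as $u_n$ for some large $n$, so the anti-linear part of $Du_{jl}(\psi)$ vanishes at $v$ for all $j$ and $l$:
  \begin{gather*}
    \frac{\psi_j^2}{|\psi|^2} \Bigl( \overline{v_l} - \frac{\overline{\psi_l}}{|\psi|^2} \sum_m \psi_m \overline{v_m} \Bigr) = 0.
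  \end{gather*}
  Choosing $j$ with $\psi_j \neq 0$, we conclude that $v \in \bC\psi$, i.e., that $\mu \in \bC\lambda$.
  Thus $S^*$, and with it $S$, has rank one.
\end{proof}

If the set is not required to be balanced, the anti-linear term can itself be taken real-linear, and even the first-order theorem is lost.
Lomonosov \cite{Lom00} found the first closed bounded convex set on which the complex Bishop-Phelps Theorem fails, and the last section of \cite{KLMW20} proposes a candidate for such a set in $c_0$.
The following is a different one, with non-empty interior.

\begin{exm}
  Let $(e_n)$ be the usual basis of complex $c_0$, and let $(l_n)$ list every positive integer infinitely often.
  The map $Rx = x + \sum_n 2^{-n-1} \overline{x_n} \, e_{l_n}$ is a real-linear isomorphism of $c_0$, so $C = R\bigl(B(c_0)\bigr)$ is a closed bounded convex body.
  We claim that no non-zero $\lambda \in \ell_1$ attains its maximum modulus on $C$.

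  Indeed, suppose that it does so at $Rx$.
  For large $n$ and $|\zeta| \leq \frac12$ we have $x \pm \zeta e_n \in B(c_0)$.
  Strict convexity of the modulus then gives
  \begin{gather*}
    0 = \lambda R(\zeta e_n) = \zeta\lambda_n + 2^{-n-1} \overline\zeta \lambda_{l_n}.
  \end{gather*}
  Taking $\zeta = \frac12$ and $\zeta = \frac i2$, we get $\lambda_{l_n} = 0$ for all large $n$, so $\lambda = 0$.
\end{exm}

\end{document}
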